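\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Mt}{\mathrm M}
\newcommand{\Dt}{\mathrm D}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Cond}{\mathbf C}
\newcommand{\id}{\mathbf 1}
\newcommand{\vo}{\mathfrak o}
\newcommand{\vp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
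\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ud}{\mathrm d}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator*{\Res}{Res}

\title{The Weyl bound for $\PGL_2$ $L$-functions at almost every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an arbitrary number field, we prove the Weyl bound for \emph{every} cuspidal representation of $\PGL_2$ of level $\fn$ and analytic conductor at most $\Nr(\fn)^3$, once $\fn$ avoids a set of ideals of density zero. There is no hypothesis on the local components, and a prescribed square may be added to the level. For spherical Hilbert newforms of every level, we also reduce by one third the exponents by which the bound of Wu and Xi exceeds the Weyl bound. The proofs amplify Motohashi's formula. For the first result, its dual side is estimated in mean square over the level.
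\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
Let $\bF$ be a number field with adele ring $\A$, and let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$ with analytic conductor $\Cond(\pi)=\prod_v\Cond(\pi_v)$. Convexity gives $L(\half,\pi)\ll\Cond(\pi)^{1/4+\epsilon}$. Our subject is the estimate
\begin{equation}\label{Weyl}
L(\half,\pi)\ll_{\bF,\epsilon}\Cond(\pi)^{1/6+\epsilon},
\end{equation}
which Wu and Xi \cite{WX} call the uniform Weyl bound. In the level aspect, the exponent $1/6$ has been reached in the following situations.
\begin{itemize}
\item Over $\Q$, the cubic moment method of Conrey--Iwaniec \cite{CI}, Young \cite{Yo} and Petrow--Young \cite{PY1,PY2} treats twisted forms of square level. Hu, Petrow and Young \cite{HPY} cover all odd square levels and the powers of a fixed prime.
\item Over number fields, Nelson \cite{Ne}, Balkanova--Frolenkov--Wu \cite{BFW} and Wu--Xi \cite{WX} treat certain square levels.
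\item Yang \cite{Y2} treats the levels $\vp^3$, with the convexity exponent at infinity, by a fourth moment.
\end{itemize}
Only $O(X^{1/2})$ levels of norm at most $X$ have these shapes. For a general level the best exponent in the literature is $5/24+\vartheta/12$, and for a prime level it is $(1+\vartheta)/5$, where $\vartheta=7/64$; see Blomer--Khan \cite{BK} and Yang \cite{Y1}.

The theorem of Wu and Xi \cite[Theorem 1.2]{WX} measures what is lost away from the squares. Suppose that $\bF$ is totally real, that $\pi$ is spherical at the real places, and that each $\pi_\vp$ has conductor exponent at most $4$ and is not supercuspidal when this exponent is $4$. Then
\begin{equation}\label{WXbound}
L(\half,\pi)\ll\Cond_1(\pi)^{1/6}\,\Cond_3(\pi)^{1/18}\,\Cond(\pi)^{1/6+\epsilon},
\end{equation}
where $\Cond_j(\pi)$ is the product of the $\Cond(\pi_\vp)$ over the primes of conductor exponent $j$. At a typical level this is weaker than convexity.

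\subsection{Main results}
Our first theorem extends \eqref{Weyl} to a set of levels of density one. The field and the local components are arbitrary.

\begin{theorem}\label{Main}
Let $\bF$ be any number field, $\fa$ a non-zero integral ideal and $0<\epsilon<1/20$. There is a set $\mathcal E$ of ideals, with $O(X^{1-5\epsilon})$ members of norm at most $X$, such that the following holds. If $\fn\notin\mathcal E$ is prime to $\fa$, then every cuspidal representation $\pi$ of $\PGL_2(\A)$ of level $\fa^2\fn$ satisfies
\[
L(\half,\pi)\ll\Cond(\pi)^{\epsilon}\Big(\Cond(\pi)^{1/6}+\big(\Cond(\pi)/\Nr(\fn)\big)^{1/4}\Big).
\]
In particular, the uniform Weyl bound \eqref{Weyl} holds for all such $\pi$ with $\Cond(\pi)\leqslant\Nr(\fn)^3$. Both implied constants depend only on $\bF$ and $\epsilon$.
\end{theorem}

\begin{remark}
Take $\bF=\Q$ and $\fa=1$. For almost all integers $N$, and for almost all primes $N$, the theorem gives \eqref{Weyl} for every holomorphic or Maass newform on $\Gamma_0(N)$ whose weight or spectral parameter is $O(N)$.
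\end{remark}

We deduce Theorem \ref{Main} from a bound for the sixth moment of the \emph{largest} central value at each level.

\begin{theorem}\label{Sixth}
Fix $A\geqslant1$. Let $X\geqslant2$ and $1\leqslant K\leqslant X^A$, and let $\fa$ be a non-zero integral ideal. For $\fn$ prime to $\fa$, let $V(\fn)$ be the maximum of $L(\half,\pi)$ over the $\pi$ of level $\fa^2\fn$ with $\Cond(\pi)\leqslant K^2\Nr(\fn)$, or $0$ if there is none. After the removal of $O(X^{1/2+\epsilon})$ ideals from the sum, we have
\[
\sum_{X<\Nr(\fn)\leqslant2X}V(\fn)^6\ll_{\bF,A,\epsilon}X^{\epsilon}\,(X^2K^2+XK^3).
\]
\end{theorem}

The last theorem has no exceptional set. It contains \eqref{WXbound}, and is stronger whenever the level is not a square.

\begin{theorem}\label{Pointwise}
Let $\bF$ be totally real, and let $\pi$ be a cuspidal representation of $\PGL_2(\A)$ of any level, spherical at the real places. Let $\Cond_*(\pi)$ be the product of the $\Cond(\pi_\vp)$ over all primes except those of conductor exponent $2$ or $3$ and the non-supercuspidal ones of conductor exponent $4$. Then
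\[
L(\half,\pi)\ll_{\bF,\epsilon}\Cond_*(\pi)^{1/9}\,\Cond_3(\pi)^{1/27}\,\Cond(\pi)^{1/6+\epsilon}.
\]
Under the hypotheses of \eqref{WXbound} one has $\Cond_*(\pi)=\Cond_1(\pi)$.
\end{theorem}

\begin{remark}
The statement one wants is \eqref{Weyl} for all $\pi$, and we have not proved it. Theorem \ref{Main} falls short in two ways: we cannot identify the exceptional levels, and the exponent exceeds $1/6$ when $\Cond(\pi)>\Nr(\fn)^3$.
\end{remark}

\subsection{Structure of this paper}
Let $\Nr(\fn)\asymp X$ and $\Cond(\pi)\asymp XK^2$. We place $\pi$ in a family of size about $XK$, which is $X^{1/2}$ times too large for \eqref{Weyl}. This excess is the source of the extra factors in \eqref{WXbound}. We remove it by amplification in the sense of Duke--Friedlander--Iwaniec \cite{DFI}, using the cubic moment twisted by Hecke eigenvalues at ideals $\fl$ of norm up to $X$. The twisted cubic moment was used in this way, for prime level over $\Q$, by Blomer--Humphries--Khan--Milinovich \cite{BHKM}.

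The dual side is a fourth moment of Hecke $L$-functions twisted by $\chi^{-1}(\fn)$. Estimating it with absolute values loses a factor $\Nr(\fl)^{1/2}$ and leads to Theorem \ref{Pointwise}. For Theorem \ref{Sixth} we recover this factor from the oscillation of $\chi^{-1}(\fn)$ as $\fn$ varies. The price is an eighth moment. As in Huxley's work \cite{Hu}, the large sieve controls this moment because the modulus $\fl$ varies too. The family has size $KX^2$, and the twist by $\fn$ shortens the relevant Dirichlet polynomial to length $K^2X$. This accounts for the range $K\leqslant X$.

Section \ref{sec:M} recalls Wu's version of Motohashi's formula. Section \ref{sec:L} constructs the local test functions, and Section \ref{sec:S} contains three mean value estimates. The theorems are proved in Sections \ref{sec:P} and \ref{sec:Q}.

\subsection{Comments on the weight functions}
Earlier applications of the cubic moment need pointwise bounds for the dual weights. These come from stationary phase and from Deligne's theorem, and they are responsible for the local hypotheses in \cite{BFW,WX}. For Theorem \ref{Sixth} we need only an $L^2$ bound, which follows from the Plancherel formula for every local type. We also need the dual weight at $\fn$ to be exactly a multiple of $\chi^{-1}(\fn)$. For this reason we use Eichler orders in place of the groups $\bK_0(\vp^r)$, and we prove that they still give non-negative weights.

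\section{Motohashi's Formula}\label{sec:M}

\subsection{Notation}
We write $\bK_v$ for the standard maximal compact subgroup and $a(y)=\mathrm{diag}(y,1)$. At a prime $\vp$ we put $q=q_\vp=\Nr(\vp)$, choose a uniformizer $\varpi$, and give volume $1$ to $\vo_\vp^\times$ and $\bK_\vp$. At an infinite place we put $q_v=2$ and $d=[\bF_v:\R]$. For a quasi-character $\chi$, define $\Re\chi$ by $|\chi|=|\cdot|^{\Re\chi}$. We set $\chi(\vp)=\chi_\vp(\varpi)$ if $\chi_\vp$ is unramified, and $\chi(\vp)=0$ otherwise. The symbol $\int_{(c)}\ud\chi$ means $\sum_{\chi_0}\int_{\Re s=c}\frac{\ud s}{2\pi i}$, where $\chi=\chi_0|\cdot|^s$ and $\chi_0$ runs over the characters of $\R_{>0}\bF^\times\backslash\A^\times$. A superscript $\Sigma$ on an $L$-function removes the factors at $\Sigma$.

The letter $B$ denotes an absolute constant and $A$ an arbitrarily large one; both may change from line to line. Implied constants may depend on $\bF$, $\epsilon$ and $A$, but never on the place. Hence their product over the primes dividing an ideal of norm $X^{O(1)}$ is $O(X^\epsilon)$. We write $U\preccurlyeq V$ for $U\ll X^{O(\epsilon)}V$.

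We use the following facts about a cuspidal representation $\sigma$ of $\PGL_2(\A)$: it is $7/64$-tempered at each place \cite{BB}, $L(\half,\sigma)\geqslant0$ \cite{Gu}, and $L(1,\sigma,\Ad)\ll\Cond(\sigma)^\epsilon$ \cite{Li}. We also use that at an infinite place, a smooth vector in the Kirillov model of a $7/64$-tempered representation satisfies
\begin{equation}\label{Sob}
W(y)\ll\mathcal S(W)\min(|y|,|y|^{-1})^{1/4},
\end{equation}
where $\mathcal S$ is a Sobolev norm of fixed order \cite[Proposition 3.2.3]{MV}.

\subsection{Local weights}
Let $\Psi$ be a Schwartz function of $x=\big(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\big)\in\Mat_2(\bF_v)$. Realize a generic irreducible unitary representation $\sigma$ of $\PGL_2(\bF_v)$ in its Kirillov model inside $L^2(\bF_v^\times)$. Up to scalars, $\ell(W)=\int W(y)\,\ud^\times y$ is its only functional invariant under the diagonal torus. The weight on the cubic side is
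\[
h(\Psi;\sigma)=\sum_W\ell(\sigma(\Psi)W)\,\overline{\ell(W)},\qquad\sigma(\Psi)=\int_{\GL_2(\bF_v)}\Psi(g)\,|\det g|\,\sigma(g)\,\ud g,
\]
where $W$ runs over an orthonormal basis. We use three normalizations of the dual weight:
\begin{gather*}
m(\Psi;\chi)=\int_{(\bF_v^\times)^4}\Psi(x)\,\chi\Big(\frac{x_1x_4}{x_2x_3}\Big)|x_1x_2x_3x_4|^{1/2}\,\ud^\times x,\\
w(\Psi;\chi)=\frac{m(\Psi;\chi)}{L(\half,\chi)^2L(\half,\chi^{-1})^2},\qquad H(\Psi;\chi)=\gamma(\half,\chi,\psi_v)^2\,m(\Psi;\chi).
\end{gather*}
By Tate's theory $w$ is entire, and $|H|=|m|$ for unitary $\chi$. If $\Phi$ is the Fourier transform of $\Psi$ in $x_1$ and $x_4$, then
\begin{equation}\label{HPhi}
H(\Psi;\chi)=\int\Phi(x)\,\chi^{-1}(x_1x_2x_3x_4)\,|x_1x_2x_3x_4|^{1/2}\,\ud^\times x\qquad(\Re\chi<\half).
\end{equation}

\subsection{The formula}
Let $\Psi=\otimes\Psi_v$. Let $\Sigma$ be a finite set of places, containing the infinite ones, outside which $\Psi_\vp=\id_{\Mat_2(\vo_\vp)}$. Put
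\[
\Mt_3(\Psi)=\int c_\Sigma(\sigma)\,L^\Sigma(\half,\sigma)^3\prod_{v\in\Sigma}h(\Psi_v;\sigma_v)\,\ud\sigma .
\]
This is a sum over the cuspidal representations, plus an integral over the unitary Eisenstein representations $\eta\boxplus\eta^{-1}$, that are unramified outside $\Sigma$. Up to positive constants of size $e^{O(|\Sigma|)}$, the factor $c_\Sigma(\sigma)$ equals $L^\Sigma(1,\sigma,\Ad)^{-1}$ in the first case and $|L^\Sigma(1,\eta^2)|^{-2}$ in the second. Each term is unchanged if $\Sigma$ is enlarged. For $\chi$ unramified outside $\Sigma$ put
\[
\Mt_4(\Psi\mid\chi)=L^\Sigma(\half,\chi)^2L^\Sigma(\half,\chi^{-1})^2\prod_{v\in\Sigma}m(\Psi_v;\chi_v),
\]
and put $\Mt_4(\Psi\mid\chi)=0$ for the other $\chi$.

\begin{theorem}[Wu \cite{Wu}; see {\cite[Theorem 3.1]{WX}}]\label{Moto}
Over any number field,
\[
\Mt_3(\Psi)+\Dt_3(\Psi)=\int_{(0)}\Mt_4(\Psi\mid\chi)\,\ud\chi+\Dt_4^+(\Psi)-\Dt_4^-(\Psi).
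\]
Here $\Dt_4^\pm(\Psi)=\Res_{s=\pm1/2}\Mt_4(\Psi\mid|\cdot|^s)$. The term $\Dt_3(\Psi)$ is a constant times the residue at $s=\half$ of the integrand of $\Mt_3(\Psi)$ at $I(s)=|\cdot|^s\boxplus|\cdot|^{-s}$, continued meromorphically from $s\in i\R$.
\end{theorem}

\section{Local Computations}\label{sec:L}

In this section the place $v$ is fixed and is mostly dropped from the notation.

\subsection{Case 1: primes of the amplifier}
Let $\lambda_\sigma$ denote the normalized Hecke eigenvalues, which are real. Define a multiplicative function by $\lambda^*_\sigma(\vp^k)=\lambda_\sigma(\vp^k)-q^{-1/2}\lambda_\sigma(\vp^{k-1})$. The Hecke relation gives
\begin{equation}\label{Hecke}
\lambda^*_\sigma(\vp)^2=\lambda^*_\sigma(\vp^2)-q^{-1/2}\lambda^*_\sigma(\vp)+1.
\end{equation}

\begin{lemma}\label{Twist}
Let $1\leqslant k\leqslant4$, and let $\Psi$ be $q^{k/2}$ times the indicator function of $\{x\in\Mat_2(\vo):\det x\in\vp^k\}$.
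\begin{enumerate}
\item We have $h(\Psi;\sigma)=\lambda_\sigma^*(\vp^k)\,h(\id_{\Mat_2(\vo)};\sigma)$.
\item Let $c$ be the conductor exponent of $\chi$. If $c>k$, then $w(\Psi;\chi)=0$. If $1\leqslant c\leqslant k$, then $w(\Psi;\chi)$ is $O(q^{-k/2})$ and depends on $\chi$ only through $c$. If $c=0$, then $q^{k/2}w(\Psi;\chi)$ is a polynomial of bounded degree and with bounded coefficients in $\alpha=\chi(\vp)q^{-1/2}$ and $\beta=\chi(\vp)^{-1}q^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\sigma(\Psi)$ is the projection onto the spherical vectors multiplied by
\[
q^{k/2}\sum_{j\geqslant k}\lambda_\sigma(\vp^j)q^{-j/2}=\lambda_\sigma^*(\vp^k)L(\half,\sigma).
\]
This proves (1). On the support of $\Psi$, either $x_1x_4$ and $x_2x_3$ have the same valuation $j<k$ and ratio in $1+\vp^{k-j}$, or both lie in $\vp^k$. Therefore
\[
q^{k/2}m(\Psi;\chi)=\sum_{\substack{0\leqslant j<k\\ j\leqslant k-c}}\frac{(j+1)^2}{1-q^{-1}}+\id_{c=0}\,\frac{(k+1-k\alpha)(k+1-k\beta)}{(1-\alpha)^2(1-\beta)^2},
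\]
and (2) follows.
\end{proof}

\subsection{Case 2: primes dividing $\fn$}
For $r\geqslant0$ let $\mathcal O_r=\{x\in\Mat_2(\vo):x_3\in\vp^r\}$, and let $\bK_0(\vp^r)$ be its unit group.

\begin{lemma}\label{Eichler}
Let $r\geqslant1$ and $\Psi=q^r\id_{\mathcal O_r}$.
\begin{enumerate}
\item We have $h(\Psi;\sigma)\geqslant0$ for all $\sigma$, and $h(\Psi;\sigma)\gg1$ if $\sigma$ has conductor exponent $r$.
\item We have $w(\Psi;\chi)=q^{r/2}\chi(\vp)^{-r}$ for unramified $\chi$, and $w(\Psi;\chi)=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is immediate, since the integral defining $m$ factors. For (1), put $h_r=h(q^r\id_{\mathcal O_r};\sigma)$ and $k_r=h(q^r\id_{\bK_0(\vp^r)};\sigma)$. Both $h_0$ and $k_r$ come from positive multiples of orthogonal projections, so they are non-negative.

If $g_1$ and $g_2$ are diagonal, then $h(\id_{g_1Eg_2};\sigma)=|\det g_1g_2|\,h(\id_E;\sigma)$. If instead $g_2$ is anti-diagonal, the uniqueness of $\ell$ gives the same identity with a sign $\varepsilon=\pm1$, the root number of $\sigma$.

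Now $\bK_0(\vp^r)$ consists of the $x\in\mathcal O_r$ with $x_1,x_4\notin\vp$. The subsets of $\mathcal O_r$ defined by $x_1\in\vp$ and by $x_4\in\vp$ are $\mathcal O_{r-1}\,\mathrm{diag}(\varpi,1)$ and $\mathrm{diag}(1,\varpi)\,\mathcal O_{r-1}$. Their intersection is $\mathrm{diag}(1,\varpi)\,\mathcal O_{r-2}\,\mathrm{diag}(\varpi,1)$ if $r\geqslant2$, and $\mathcal O_1\big(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\big)$ if $r=1$. Inclusion--exclusion gives
\begin{equation}\label{Rec}
k_1=(1+\varepsilon q^{-1})h_1-2h_0,\qquad k_r=h_r-2h_{r-1}+h_{r-2}\quad(r\geqslant2).
\end{equation}
Thus $h_1\geqslant\frac23(k_1+2h_0)\geqslant h_0$. By induction $h_r-h_{r-1}\geqslant k_r$ for $r\geqslant2$, so $h_r\geqslant\frac23k_r\geqslant0$ for all $r\geqslant1$. If $\sigma$ has conductor exponent $r$ and newvector $W$, then $k_r\asymp|\ell(W)|^2/\|W\|^2$. This ratio equals $1$ for $r\geqslant2$ and $(q\pm1)/(q\mp1)$ for $r=1$.
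\end{proof}

\subsection{Case 3: infinite places and primes dividing $\fa$}

\begin{definition}\label{Adapt}
Let $T\geqslant2$. At a finite place, $\Psi$ has \emph{scale} $T=q^k$ if it is supported in $\Mat_2(\vo)$, periodic modulo $\vp^k$ and $O(T^B)$. At an infinite place, $\Psi$ has scale $T$ if it is supported in a fixed compact set and its derivatives of order $j$ are $O_j(T^{B+j/d})$. We call $\Psi$ \emph{$T$-adapted} if it has scale $T$ and
\[
w(\Psi;|\cdot|^s)\ll T^{1+O(\epsilon)}\quad(|s-\half|\leqslant\epsilon),\qquad\int_{\widehat{\bF_v^\times}}|m(\Psi;\chi)|^2\,\ud\chi\ll T^{1+O(\epsilon)},
\]
where $\ud\chi$ is the measure dual to $\ud^\times y$.
\end{definition}

If $\Psi$ has scale $T$, then
\begin{equation}\label{Hcrude}
H(\Psi;\chi)\ll T^{B+2|\Re\chi|}\,(1+\Cond(\chi)/T)^{-A}\qquad(-A\leqslant\Re\chi\leqslant\tfrac14),
\end{equation}
and at a finite place $H(\Psi;\chi)=0$ for $\Cond(\chi)>T$. Indeed, the function $\Phi$ in \eqref{HPhi} is supported on $|x_2|,|x_3|\ll1$, and it vanishes or decays rapidly once $|x_1|$ or $|x_4|$ exceeds a constant times $T$. The dependence on $\Cond(\chi)$ follows from invariance under $x_2\mapsto x_2(1+\vp^k)$, or from integration by parts in $x_2$ with respect to $\ud^\times x_2$.

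Let $G=\PGL_2(\bF_v)$. Let $f\in C_c^\infty(G)$ be supported in $\bK$ if $v$ is finite, and in a fixed compact set otherwise. Put $\Psi_f(g)=f(g)\eta(|\det g|)$, where $\eta$ is the indicator function of $\{1\}$ or a fixed smooth bump function, normalized so that $\int\Psi_f(zg)|\det zg|\,\ud^\times z=f(g)$. Then $\sigma(\Psi_f)=\sigma(f)$. Let $\rho_Y$ be the measure $\ud^\times y$ on $\{a(y):q^{-Y}\leqslant|y|\leqslant q^Y\}$, and put $f_Y=\rho_Y*f*\rho_Y$.

\begin{lemma}\label{Planch}
Suppose that $\Psi_f$ has scale $T$, that $\sigma(f)\geqslant0$ and $\|\sigma(f)\|\ll1$ for all irreducible unitary $\sigma$, and that $f_Y(1)\ll Y^2T^{1+\epsilon}$ for all integers $Y\geqslant1$. Then $\Psi_f$ is $T$-adapted.
\end{lemma}

\begin{proof}
Use the coordinates $x=z\,a(y_1)\gamma_ta(y_2)$, where $\gamma_t=\big(\begin{smallmatrix}1+t&1\\t&1\end{smallmatrix}\big)$, and put $u=x_1x_4/(x_2x_3)=(1+t)/t$. Then
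\[
\ud^\times x=\ud^\times z\,\ud^\times y_1\,\ud^\times y_2\,\ud^\times u,\qquad\ud^\times u\asymp\frac{\ud t}{|t(1+t)|},\qquad|x_1x_2x_3x_4|=|t(1+t)|\,|\det x|^2.
\]
So the Haar measure of $G$ is $\asymp\ud^\times y_1\,\ud^\times y_2\,\ud t$, and for $|\Re\chi|<\half$,
\begin{equation}\label{Orb}
m(\Psi_f;\chi)=\int J(t)\,|t(1+t)|^{1/2}\chi(u)\,\ud^\times u,\qquad J(t)=\iint f(a(y_1)\gamma_ta(y_2))\,\ud^\times y_1\,\ud^\times y_2 .
\end{equation}
The support of $f$ forces $|t|\ll1$, $1\ll|y_1y_2|\ll|1+t|^{-2}$ and $|t|^2\ll|y_1/y_2|\ll1$. Hence there is an integer $Y(t)\ll1+\big|\log_q|t(1+t)|\big|$ such that
\begin{equation}\label{JY}
J(t)=f_Y(a(y_1)\gamma_ta(y_2))\qquad\text{for }Y\geqslant Y(t),\ \ q^{-1}\leqslant|y_1|,|y_2|\leqslant q.
\end{equation}
The function $f_Y$ is positive definite, and $\|\sigma(f_Y)\|\ll Y^2$. Thus $|f_Y|\leqslant f_Y(1)$, and the Plancherel formula for $G$ gives $\|f_Y\|_2^2\ll Y^2f_Y(1)$. The first inequality yields
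\begin{equation}\label{Jsup}
J(t)\ll Y(t)^2\,T^{1+\epsilon}.
\end{equation}

By \eqref{Orb} and Parseval, $\int|m|^2\ud\chi\asymp\int|J|^2\ud t$. The range $|t(1+t)|\leqslant T^{-2}$ contributes $O(T^{3\epsilon})$ by \eqref{Jsup}. By \eqref{JY}, the rest contributes $O(\|f_Y\|_2^2)$ for some $Y\ll\log T$, and this is $O(T^{1+2\epsilon})$.

It remains to bound $w$. Let $Z(s)=1-q^{s-1/2}$ if $v$ is finite, and $Z(s)=(s-\half)/(s+1)$ otherwise. The function $Z(s)^2m(\Psi_f;|\cdot|^s)$ is holomorphic and $O(T^B)$ for $\frac14\leqslant\Re s\leqslant\frac34$. To see this, sum the geometric series in $x_2$ and $x_3$, or integrate by parts once in each of their radial variables. On the line $\Re s=\half-\epsilon$ it is $O(T^{1+\epsilon})$, by \eqref{Orb} and \eqref{Jsup}. The three lines theorem now gives the bound on $|s-\half|\leqslant\epsilon$.
\end{proof}

\begin{proposition}\label{Short}
Let $\pi_v$ be a local component of a cuspidal representation, and let $X$ be large. Assume one of the following:
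\begin{enumerate}
\item $v$ is finite, $\pi_v$ has conductor exponent $2k\geqslant2$, and $T=q^k$;
\item $v$ is infinite, and $X^{2\epsilon}\Cond(\pi_v)^{1/2}\leqslant T\leqslant X^{O(1)}$.
\end{enumerate}
Then there is a $T$-adapted, $\bK$-finite $\Psi\in C_c^\infty(\GL_2(\bF_v))$ such that $h(\Psi;\sigma)\geqslant0$ for all $\sigma$, and $h(\Psi;\pi_v)\gg1$.
\end{proposition}

\begin{proof}
In both cases we take $\Psi=\Psi_f$ and verify the hypotheses of Lemma \ref{Planch}. The non-negativity of $h$ then follows from that of $\sigma(f)$.

(1) By newvector theory \cite{Ca}, the vectors fixed by $a(\vo^\times)$ and by the principal congruence subgroup $\bK(\vp^k)$ form a line. It is spanned by a diagonal translate $W_0$ of the newvector, and $\ell(W_0)=\|W_0\|=1$. Since this fixed space is a line, the representation $\kappa$ of $\bK$ generated by $W_0$ is irreducible.

Decompose $\kappa$ according to the characters $\xi$ of $a(\vo^\times)$ modulo $\vp^k$. After a diagonal translation, the $\xi$-eigenspace consists of vectors of level $\vp^{2k}$ in $\pi_v\otimes\xi^{-1}$, so its dimension is at most $2k+1$. Hence $\dim\kappa\leqslant(2k+1)q^k$.

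Let $f=e_\kappa=\dim\kappa\cdot\overline{\mathrm{tr}\,\kappa}$ be the idempotent of $\kappa$. Each $\sigma(f)$ is an orthogonal projection, $\Psi_f$ has scale $q^k$, and $h(\Psi_f;\pi_v)\geqslant1$. Finally,
\[
f_Y(1)=(2Y+1)\int_{\vo^\times}f(a(y))\,\ud^\times y=(2Y+1)\dim\kappa\ll YT^{1+\epsilon}.
\]

(2) Put $\tau=T^{1/d}$. Let $\{X_j\}$ and $\{Y_j\}$ be orthonormal bases of the compact and non-compact parts of the Cartan decomposition of $\mathrm{Lie}(G)$, with $Y_j=iX_j$ in the complex case. Put
\[
\Delta_\bK=-\sum X_j^2,\qquad\Delta_1=\Delta_\bK-\sum Y_j^2,\qquad\Delta_2=\Delta_1-\sum X_jY_j,
\]
where the last sum is omitted in the real case. Each $\Delta_i$ is the Laplacian of a left invariant Riemannian metric on $G$ and commutes with $\bK$. The operators $\Omega_1=\Delta_1-2\Delta_\bK$ and $\Omega_2=\Delta_2-\Delta_1$ are central, and $\Omega_1+2i\Omega_2$ is the Casimir operator over $\bF_v$. Let $\omega_\sigma$ be its eigenvalue on $\sigma$, and put $\omega_0=\omega_{\pi_v}$. Then $1+|\omega_\sigma|\asymp\Cond(\sigma)^{1/d}$.

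The eigenvalue $\omega_\sigma$ is an affine function of $\nu^2$, where $\nu$ is the spectral parameter, and the Plancherel measure $\mu$ has density $O((1+|\nu|)^d)$. Therefore
\begin{equation}\label{Pl}
\mu\{\sigma:|\omega_\sigma-\omega_0|\leqslant M\}\ll M^d\qquad(M\geqslant\tau).
\end{equation}

\emph{Construction.} Fix an even Schwartz function $\phi\geqslant0$ with $\phi(0)=1$ and compactly supported Fourier transform. Put $\phi_r(x)=\phi(x-r)+\phi(x+r)$. Let $\mathcal K$ be the set of $\bK$-types of $\pi_v$ on which $\Delta_\bK\leqslant\tau^2$. For $\kappa\in\mathcal K$, let $r_i(\kappa)\ll\tau$ be the eigenvalue of $\sqrt{\Delta_i}$ on the $\kappa$-isotypic part of $\pi_v$. Define
\[
f=\sum_{\kappa\in\mathcal K}\phi_{r_1(\kappa)}\big(\sqrt{\Delta_1}\big)\,\phi_{r_2(\kappa)}\big(\sqrt{\Delta_2}\big)\,e_\kappa .
\]
By finite propagation speed \cite{CGT}, $f$ is smooth and supported in a fixed compact set. If $\sqrt{\Delta_i}$ acts on the $\kappa$-part of $\sigma$ by $s_i$, then $\sigma(f)$ acts there by $\phi_{r_1}(s_1)\phi_{r_2}(s_2)$. This scalar is non-negative, and it is at least $1$ for $\sigma=\pi_v$. Since
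\[
|\omega_\sigma-\omega_0|\ll\max_i|s_i^2-r_i^2|\ll\tau\,(1+\max_i|s_i-r_i|)^2,
\]
the scalar is $O\big((1+|\omega_\sigma-\omega_0|/\tau)^{-A}\big)$. The $\bK$-types of $\sigma$ have multiplicity one, so $\sigma(f)$ has rank $O(T)$. The Plancherel formula and \eqref{Pl} now give $\|\Delta_1^jf\|_2\ll_j\tau^{2j}T$. By elliptic regularity, $\Psi_f$ has scale $T$.

\emph{The value $f_Y(1)$.} Let $\sigma$ be tempered, and let $W$ run over an orthonormal basis of its $\mathcal K$-part. The number $(\sigma(\rho_Y)W)(y)$ is the inner product of $W$ with the indicator function of a set of measure $O(Y)$. Bessel's inequality gives $\sum_W|(\sigma(\rho_Y)W)(y)|^2\ll Y$. We use this when $|\log_2|y||\leqslant Y+B\log(T+|\omega_\sigma|)$, and \eqref{Sob} for the other $y$. The result is
\[
\sum_W\|\sigma(\rho_Y)W\|^2\ll Y^2\log(T+|\omega_\sigma|).
\]
By \eqref{Pl}, we obtain $f_Y(1)=\int\mathrm{tr}\,\sigma(f_Y)\,\ud\mu(\sigma)\ll Y^2T^{1+\epsilon}$.

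\emph{The lower bound.} Let $\tau_0=\tau X^{-\epsilon}$, so that $1+|\omega_0|\ll\tau_0^2$. Fix a non-negative $W_1\in C_c^\infty(\bF_v^\times)$ of norm $1$, and let $W_0(y)=W_1(y/\tau_0)$ in the Kirillov model of $\pi_v$. Up to constants, the upper nilpotent element of the Lie algebra acts by multiplication by $y$, and the diagonal element acts by $y\partial_y$. By the Casimir relation, the lower nilpotent element acts by $y^{-1}$ times the sum of $\omega_0$ and a quadratic polynomial in $y\partial_y$. In the complex case the conjugate operators occur as well. So an element of degree $j$ of the enveloping algebra maps $W_0$ to a vector of norm $O(\tau_0^j)$.

Let $W_0'$ be the projection of $W_0$ to the $\mathcal K$-part. Applying powers of $\Delta_\bK$ gives $\mathcal S(W_0-W_0')\ll\tau_0^B(\tau_0/\tau)^A\ll X^{-1}$. By \eqref{Sob}, $\ell(W_0')=\ell(W_1)+O(X^{-1})$. Hence $h(\Psi_f;\pi_v)\geqslant|\ell(W_0')|^2\gg1$.
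\end{proof}

\subsection{Case 4: an auxiliary prime}\label{Aux}
At one unramified prime $\vp_0$ we take for $\Psi$ the sixth convolution power of $\id_\bK-\id_{\bK a(\varpi)\bK}+q\,\id_{\varpi\bK}$ on $\GL_2$. Then $\sigma(\Psi)$ is the spherical projection multiplied by $L(\half,\sigma)^{-6}$. So $h(\Psi;\sigma)\geqslant0$, and $h(\Psi;\sigma)\gg1$ if $\sigma$ is unramified and $7/64$-tempered. The function $\Psi$ has scale $q^{13}$, and $w(\Psi;\chi)\ll q^B$ for $|\Re\chi|\leqslant1$. It is therefore $q^{B_0}$-adapted for some absolute integer $B_0$. Its purpose is to make $\Dt_3$ vanish.

\section{Mean Value Estimates}\label{sec:S}

Let $X$ be large and put $P=X^{1/2}$. Let $S$ be a finite set of places containing the infinite ones. Let $T_v\geqslant q_v$ be given for $v\in S$, with $T=\prod_{v\in S}T_v\leqslant X^{O(1)}$. Denote by $\cP$ the set of primes outside $S$ with norm in $(P,2P]$, and by $\cL$ the set of products of at most two primes of $\cP$, not necessarily distinct. For $\ff\in\cL$, let $\cX_\ff$ be the set of unitary Hecke characters whose conductor outside $S$ is exactly $\ff$, and which satisfy $\Cond(\chi_v)\leqslant T_v$ at the finite $v\in S$ and $\Cond(\chi_v)\leqslant X^\epsilon T_v$ at the infinite $v$.

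\subsection{Averaging over the modulus}
The first estimate is a standard form of the large sieve.

\begin{lemma}\label{LS}
For $1\leqslant Q,M\leqslant X^{O(1)}$ and coefficients $b_\fm$ supported on ideals prime to $S$,
\[
\sum_{\ff\in\cL,\ \Nr(\ff)\leqslant Q}\int_{\cX_\ff}\Big|\sum_{\Nr(\fm)\leqslant M}b_\fm\chi(\fm)\Big|^2\ud\chi\preccurlyeq(TQ^2+M)\sum_\fm|b_\fm|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $b$ is supported on $M/2<\Nr(\fm)\leqslant M$. Multiplying every $\fm$ by one power of a prime outside $S$ of norm $O(\log X)$ leaves the left side unchanged. So we may also assume that $M\geqslant X^{([\bF:\Q]+1)\epsilon}TQ^2$.

Fix a non-negative $U\in C_c^\infty(\R_{>0})$ with $U\geqslant1$ on $[\frac12,1]$. By duality and Schur's test, it suffices to show that
\[
k(\chi,\chi')=\sum_{(\fm,S)=1}\chi(\fm)\overline{\chi'(\fm)}\,U(\Nr(\fm)/M)
\]
has $L^1$ norm $O(M)$ in $\chi'$ over the family. The sum involves a possibly imprimitive character, whose modulus has norm times archimedean conductor $O(MX^{-\epsilon})$. Apply Mellin inversion, move far to the left, and use the functional equation. This gives $k(\chi,\chi')\ll X^{-A}$, apart from a polar term $O(M(1+|t|)^{-2})$ when $\chi'=\chi|\cdot|^{it}$. The family has measure $X^{O(1)}$, so the claim follows.
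\end{proof}

\subsection{Averaging over the level}
In the next lemma, the weights may depend on $\fn$ in an arbitrary way. This is what permits the maximum over $\pi$ in Theorem \ref{Sixth}.

\begin{lemma}\label{Level}
Let $\ff\in\cL$, and let $\cN$ be a set of ideals prime to $S$ and $\ff$, with norms at most $2X$. For $\fn\in\cN$ and $v\in S$, let $\Psi_{\fn,v}$ be $T_v$-adapted, and put $H_\fn(\chi)=\prod_{v\in S}H(\Psi_{\fn,v};\chi_v)$. Then for every $g\in L^2(\cX_\ff)$,
\[
\sum_{\fn\in\cN}\Big|\int_{\cX_\ff}H_\fn(\chi)\,\chi^{-1}(\fn)\,g(\chi)\,\ud\chi\Big|^2\preccurlyeq TX\int_{\cX_\ff}|g|^2\,\ud\chi .
\]
\end{lemma}

\begin{proof}
Write $H(\Psi_{\fn,v};\chi)=\int\widetilde H_{\fn,v}(y)\chi^{-1}(y)\,\ud^\times y$. We bound the $L^2$ norm of $\widetilde H_{\fn,v}$ on the shell $q_v^j\leqslant|y|<q_v^{j+1}$ in two ways: by Parseval, and by Mellin inversion with \eqref{Hcrude} on $\Re\chi=\pm\frac14$. The norm is $O(b_v(j))$, where
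\[
b_v(j)=\min\big(T_v^{1/2+O(\epsilon)},\,T_v^Bq_v^{-|j|/4}\big),\qquad\sum_{j\in\mathbb Z}b_v(j)\ll T_v^{1/2+O(\epsilon)}.
\]

Define $\varphi(z)=\int_{\cX_\ff}g(\chi)\chi^{-1}(z)\,\ud\chi$ on $\bF^\times\backslash\A^\times$, so that $\|\varphi\|_2\asymp\|g\|_2$. Let $\varpi_\fn$ be an idele generating $\fn$ and equal to $1$ away from $\fn$. The integral in the lemma equals $\int_{\bF_S^\times}\prod_v\widetilde H_{\fn,v}(y_v)\,\varphi(y\varpi_\fn)\,\ud^\times y$. By the inequalities of Cauchy and Minkowski, it suffices to prove that
\begin{equation}\label{Cell}
\sum_{\fn\in\cN}\int_{\mathcal C}|\varphi(y\varpi_\fn)|^2\,\ud^\times y\ll X\|\varphi\|_2^2
\end{equation}
for each product $\mathcal C\subset\bF_S^\times$ of shells.

The function $\varphi$ is invariant under the group $\mathcal U$ of unit ideles outside $S$ that are congruent to $1$ modulo $\ff$. This group has volume at least $\Nr(\ff)^{-1}$. So the left side of \eqref{Cell} is at most $\Nr(\ff)\int_{\mathcal D}|\varphi|^2$, where $\mathcal D=\bigsqcup_\fn\mathcal C\varpi_\fn\mathcal U$.

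Suppose that $z\in\mathcal C\varpi_\fn\mathcal U$ and $\alpha z\in\mathcal D$ with $\alpha\in\bF^\times$. Then $\alpha-1\in\ff\fn^{-1}$, and $|\alpha|_v\leqslant2$ for $v\mid\infty$. An ideal lattice has $O(1+1/\text{norm})$ points in a bounded box, so there are $O(1+X/\Nr(\ff))$ such $\alpha$. Since $\Nr(\ff)\leqslant4X$, this proves \eqref{Cell}.
\end{proof}

\subsection{The size of the amplifier}
The following argument is of the type introduced by Duke and Kowalski \cite{DK}. Let $P_0\asymp P/\log P$ be the number of all primes with norm in $(P,2P]$.

\begin{lemma}\label{Amp}
Let $\fa$ be given. For all but $O(X^{1/2+\epsilon})$ ideals $\fn$ prime to $\fa$ with $\Nr(\fn)\leqslant2X$, every $\pi$ of level $\fa^2\fn$ with $\Cond(\pi)\leqslant X^A$ satisfies
\begin{equation}\label{Good}
\sum_{P<\Nr(\vp)\leqslant2P,\ \vp\nmid\fa\fn}\lambda_\pi(\vp)^2\geqslant P_0/2 .
\end{equation}
\end{lemma}

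\begin{proof}
We use the following consequence of the large sieve of Thorner and Zaman \cite[Theorem 1.1]{TZ}. If $N$ exceeds a sufficiently large power of $Q$, then
\begin{equation}\label{TZ}
\sum_{\Cond(\Pi)\leqslant Q}\Big|\sideset{}{'}\sum_{\Nr(\fm)\leqslant N}b_\fm\lambda_\Pi(\fm)\Big|^2\ll N^{1+\epsilon}\sum_\fm|b_\fm|^2 .
\end{equation}
Here $\Pi$ runs over the cuspidal representations of $\PGL_3(\A)$, and the dash restricts $\fm$ to be prime to the level of $\Pi$.

Discard the $O(X^{1/2})$ square-full $\fn$. For the others, $\pi$ is a twist of the Steinberg representation at each $\vp\,\|\,\fn$. So $\Pi=\Ad\,\pi$ is cuspidal \cite{GJ}, is ramified at these primes, and has $\Cond(\Pi)\leqslant X^{O(1)}$. For $P<\Nr(\vp)\leqslant2P$, put $u_\vp=\lambda_\Pi(\vp)$ if $\Pi_\vp$ is unramified, and $u_\vp=0$ otherwise. Then $u_\vp\ll P^{7/32}$, and $u_\vp=\lambda_\pi(\vp)^2-1$ for all but $O(1)$ of these primes. If \eqref{Good} fails, it follows that $-2P_0\leqslant\sum u_\vp\leqslant-P_0/3$.

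For $j\geqslant2$ we have $\sum|u_\vp|^j\ll P^{j-1/2}$. Newton's identities then show, for fixed $k$, that the $k$-th elementary symmetric function of the $u_\vp$ is $(\sum u_\vp)^k/k!+O(P^{k-1/2})$. Its modulus is therefore $\gg P_0^k$. Apply \eqref{TZ} with $N=(2P)^k$, with $k$ large, and with $b$ the indicator function of the products of $k$ distinct primes in our range. We find that only $O(X^\epsilon)$ representations $\Pi$ can occur. Each remaining exceptional $\fn$ is a square-full ideal times a divisor of the level of such a $\Pi$, which proves the lemma.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Sixth}}\label{sec:P}

\subsection{Choice of test functions}
We begin with Theorem \ref{Sixth}, and may assume that $X$ is large. Remove the exceptional ideals of Lemma \ref{Amp}, and those with $V(\fn)=0$. For each remaining $\fn$, choose $\pi=\pi_\fn$ with $L(\half,\pi)=V(\fn)$, and a prime $\vp_0\nmid\fa\fn$ of norm $O(\log X)$. Let $S$ consist of $\vp_0$, the primes dividing $\fa$, and the infinite places.

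Put $T_{\vp_0}=\Nr(\vp_0)^{B_0}$, and $T_\vp=\Nr(\vp)^k$ for $\vp^k\,\|\,\fa$. For $v\mid\infty$, let $T_v$ be the least power of $2$ exceeding $X^{2\epsilon}\Cond(\pi_v)^{1/2}$. There are $(\log X)^{O(1)}$ possibilities for $\vp_0$ and the $T_v$. It therefore suffices to sum over a set $\cN$ of ideals on which these data are constant. Note that $T\preccurlyeq K$.

For $\fn\in\cN$ and $\fl\in\cL$ prime to $\fn$, define $\Psi^{\fn,\fl}$ place by place:
\begin{itemize}
\item at $v\in S$, take the function of \S\ref{Aux} or of Proposition \ref{Short};
\item at $\vp^r\,\|\,\fn$, take the function of Lemma \ref{Eichler};
\item at $\vp^k\,\|\,\fl$, take the function of Lemma \ref{Twist};
\item elsewhere, take $\id_{\Mat_2(\vo_\vp)}$.
\end{itemize}
By Section \ref{sec:L} and the facts recalled in Section \ref{sec:M},
\begin{equation}\label{Pos}
\Mt_3(\Psi^{\fn,\fl})=\int\lambda_\sigma^*(\fl)\,\ud\nu_\fn(\sigma),\qquad\nu_\fn\geqslant0,\qquad V(\fn)^3\preccurlyeq\nu_\fn(\{\pi_\fn\}),
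\end{equation}
where the measure $\nu_\fn$ does not depend on $\fl$.

On the dual side, only characters whose conductor $\ff$ outside $S$ divides $\fl$ contribute. Put $w_\fl(\chi)=\prod_{\vp\mid\fl}w(\Psi^{\fn,\fl}_\vp;\chi_\vp)$, and define $H_\fn$ as in Lemma \ref{Level}. Lemma \ref{Eichler} and the functional equation give
\begin{equation}\label{Dual}
\Mt_4(\Psi^{\fn,\fl}\mid\chi)=\Nr(\fn)^{1/2}\,\chi^{-1}(\fn)\,H_\fn(\chi)\,w_\fl(\chi)\,\varepsilon^S(\half,\chi)^2\,L^S(\half,\chi^{-1})^4 ,
\end{equation}
where $|\varepsilon^S(\half,\chi)|\asymp\Nr(\ff)^{-\Re\chi}$.

\subsection{Estimates for degenerate terms}\label{Deg}
We claim that $\Dt_3(\Psi^{\fn,\fl})=0$. Let $\Sigma=S\cup\{\vp\mid\fn\}$. The integrand of $\Mt_3$ at $I(s)$ is a constant times
\[
\lambda^*_{I(s)}(\fl)\,\frac{\zeta^\Sigma(\half+s)^3\,\zeta^\Sigma(\half-s)^3}{\zeta^\Sigma(1+2s)\,\zeta^\Sigma(1-2s)}\prod_{v\in\Sigma}h(\Psi_v;I(s)_v).
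\]
If $\Psi_v$ is $\bK$-finite with compact support in $\GL_2$, then $h(\Psi_v;I(s)_v)$ is a finite sum of entire functions times products of two local Hecke integrals. Each Hecke integral is an entire multiple of $\zeta_v(\half+s)\zeta_v(\half-s)$. So $h(\Psi_v;I(s)_v)$ has at most a double pole at $s=\half$. The same holds for $\id_{\Mat_2(\vo_\vp)}$, whose weight is a constant times the Euler factor of the quotient above. By \eqref{Rec} it also holds at $\vp\mid\fn$.

The function $\zeta^\Sigma$ vanishes to order $|\Sigma|-1$ at $0$. The factor $L(\half,I(s)_{\vp_0})^{-6}$ supplies a further zero of order $6$. The order of the pole at $s=\half$ is thus at most
\[
3-2(|\Sigma|-1)+2|\Sigma|-6<0,
\]
which proves the claim.

Let $\Lambda_\bF$ be the completed zeta function. Then $\Mt_4(\Psi^{\fn,\fl}\mid|\cdot|^s)$ equals $\Lambda_\bF(\half+s)^2\Lambda_\bF(\half-s)^2$ times the product of the local weights $w$. Integrating over $|s-\half|=\epsilon$, and using Definition \ref{Adapt} with Lemmas \ref{Twist} and \ref{Eichler}, we get
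\[
\Dt_4^+(\Psi^{\fn,\fl})\preccurlyeq XK\,\Nr(\fl)^{-1/2}.
\]
Moving the contour in Theorem \ref{Moto} to $\Re\chi=-1$ crosses only the pole at $|\cdot|^{-1/2}$, and its residue cancels $\Dt_4^-$. Hence
\begin{equation}\label{Split}
|\Mt_3(\Psi^{\fn,\fl})|\preccurlyeq\frac{XK}{\Nr(\fl)^{1/2}}+|E(\fn,\fl)|,\qquad E(\fn,\fl)=\int_{(-1)}\Mt_4(\Psi^{\fn,\fl}\mid\chi)\,\ud\chi .
\end{equation}
We put $E(\fn,\fl)=0$ if $\fl$ is not prime to $\fn$.

\subsection{Bounding the dual moment}

\begin{proposition}\label{Var}
We have $\sum_{\fn\in\cN}\sum_{\fl\in\cL}|E(\fn,\fl)|^2\preccurlyeq P^2\,(X^2K^2+XK^3)$.
\end{proposition}

\begin{proof}
Fix $\ff\mid\fl$. On the characters with conductor $\ff$ outside $S$, Lemma \ref{Twist} writes $w_\fl(\chi)$ as a sum of $O(1)$ terms $c\,\Nr(\fl)^{-1/2}\chi(\fb)$. Here $\fb$ is a fractional ideal composed of primes dividing $\fl$ but not $\ff$, and $c\ll\min(1,\Nr(\fb)^{-1/2})$. We sort these terms into $O(1)$ classes according to
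\[
\Nr(\fl)\asymp P^e,\qquad\Nr(\ff)\asymp P^i,\qquad\Nr(\fb)\asymp P^j,
\]
where $0\leqslant i\leqslant e\leqslant2$ and $j=O(1)$ are integers. It suffices to treat one class.

Expand $L^S(\half,\chi^{-1})^4=\sum_{(\fm,S)=1}d_4(\fm)\chi^{-1}(\fm)\Nr(\fm)^{-1/2}$ in \eqref{Dual}. By \eqref{Hcrude}, the integral of the $\fm$-th term over $\Re\chi=-A$ is
\[
\ll X^{O(1)}\Big(\frac{T^2\,\Nr(\ff)^2\,\Nr(\fb)}{X\,\Nr(\fm)}\Big)^{A},
\]
where the exponent $O(1)$ does not depend on $A$. So the terms with $\Nr(\fm)>M:=T^2P^{2i+j}X^{\epsilon-1}$ are negligible. For the other terms we return to $\Re\chi=0$, crossing no pole. By \eqref{Hcrude} we may then restrict $\chi$ to $\cX_\ff$. What remains is
\[
c\,\frac{\Nr(\fn)^{1/2}}{\Nr(\fl)^{1/2}}\int_{\cX_\ff}H_\fn(\chi)\,\chi^{-1}(\fn)\,\chi(\fb)\,\varepsilon^S(\half,\chi)^2\,G(\chi)\,\ud\chi,\qquad G(\chi)=\sum_{\substack{\Nr(\fm)\leqslant M\\(\fm,S)=1}}\frac{d_4(\fm)\overline{\chi(\fm)}}{\Nr(\fm)^{1/2}}.
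\]
By Lemma \ref{Level}, the sum over $\fn$ of the squared modulus of this expression is
\[
\preccurlyeq\min(1,P^{-j})\,P^{-e}X^2K\int_{\cX_\ff}|G|^2\,\ud\chi .
\]
Each $\ff$ divides $O(P^{e-i})$ of the ideals $\fl$ in the class. By Lemma \ref{LS}, the sum over $\fl$ and $\ff$ is
\[
\preccurlyeq\min(1,P^{-j})\,P^{-i}X^2K\Big(KP^{2i}+\frac{K^2P^{2i+j}}{X}\Big)\leqslant P^i\,(X^2K^2+XK^3).\qedhere
\]
\end{proof}

\subsection{Amplification}
For $\fn\in\cN$ put $\Lambda=\sum\lambda^*_{\pi_\fn}(\vp)^2$, where the sum is over the $\vp\in\cP$ not dividing $\fn$. By \eqref{Good}, $\Lambda\gg P/\log P$. For these primes set $x_\vp=\Lambda^{-1/2}\lambda^*_{\pi_\fn}(\vp)$. By \eqref{Hecke},
\[
\Big(\sum_\vp x_\vp\lambda^*_\sigma(\vp)\Big)^2=\sum_{\fl\in\cL}y_\fl\,\lambda_\sigma^*(\fl),\qquad\sum_\fl y_\fl^2\ll1 .
\]
The left side is non-negative, and equals $\Lambda$ at $\sigma=\pi_\fn$. Integrate against $\nu_\fn$, and use \eqref{Pos}, \eqref{Split} and Cauchy's inequality. Since $\sum_{\fl\in\cL}\Nr(\fl)^{-1}\ll1$, we obtain
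\[
P^2\,V(\fn)^6\preccurlyeq X^2K^2+\sum_{\fl\in\cL}|E(\fn,\fl)|^2 .
\]
Now sum over the $O(X)$ ideals $\fn\in\cN$ and apply Proposition \ref{Var}. As $P^2=X$, Theorem \ref{Sixth} follows after renaming $\epsilon$.\qed

\begin{proof}[Proof of Theorem \ref{Main}]
Divide the representations dyadically according to $X<\Nr(\fn)\leqslant2X$ and $K/2<(\Cond(\pi)/\Nr(\fn))^{1/2}\leqslant K$. If $X$ is bounded or $K>X^{1/\epsilon}$, the convexity bound suffices. There remain $O(\log X)$ values of $K$. For each of them, apply Theorem \ref{Sixth} with $\epsilon/2$ in place of $\epsilon$. It shows that
\[
V(\fn)\leqslant X^\epsilon\big((XK^2)^{1/6}+K^{1/2}\big)
\]
for all but $O(X^{1-11\epsilon/2})$ ideals $\fn$ in the dyadic range. We take $\mathcal E$ to be the union of these exceptional sets.
\end{proof}

\section{Proof of Theorem \ref{Pointwise}}\label{sec:Q}

Put $X=\Cond(\pi)$, which we may assume to be large, and $C_v=\Cond(\pi_v)$. Let $S$ consist of the real places and the primes where $\pi$ is ramified. Put $\delta_v=C_v^{1/2}$ at the primes contributing to $\Cond_*(\pi)$, put $\delta_v=q_v^{1/2}$ at the primes of conductor exponent $3$, and put $\delta_v=1$ elsewhere. Thus
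\[
\delta:=\prod_v\delta_v=\Cond_*(\pi)^{1/2}\Cond_3(\pi)^{1/6}.
\]

\subsection{Choice of test functions}
For each $v\in S$ there is a function $\Psi_v$ with the following properties.
\begin{enumerate}
\item We have $h(\Psi_v;\cdot)\geqslant0$ and $h(\Psi_v;\pi_v)\gg C_v^{-\epsilon}$. Moreover, $h(\Psi_v;I(s)_v)$ has at most a double pole at $s=\half$.
\item For unitary $\chi$ we have $m(\Psi_v;\chi)\ll\delta_v$. If $v$ is finite, this weight vanishes for $\Cond(\chi)>C_v^{1/2}/\delta_v$. If $v$ is real, it is $O(\Cond(\chi)^{-A})$ for $\Cond(\chi)>C_v^{1/2+\epsilon}$.
\item Each fixed Laurent coefficient of $w(\Psi_v;|\cdot|^s)$ at $s=\pm\half$ is $O(\delta_vC_v^{1/2+\epsilon})$.
\end{enumerate}
At the primes contributing to $\Cond_*(\pi)$, we take the function of Lemma \ref{Eichler}. We do the same at any other prime of $S$ above $2$; its conductor is bounded, so only constants are affected.

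At the remaining places we take the functions of Wu and Xi, normalized as in (1). Those at the real places and at the non-supercuspidal primes come from \cite{BFW}. The bounds in (1) and (2) are collected in \cite[\S6.1]{WX}, and those in (3) in \cite[\S6.3]{WX}. As for the pole in (1), the weight at a real place is an explicit entire function of $s$, and at a finite place $\Psi_v$ has compact support in $\GL_2$.

We complete the choice as before. At a prime $\vp_0\notin S$ of norm $O(\log X)$ we use \S\ref{Aux}. At the primes of an ideal $\fl$ we use Lemma \ref{Twist}; here $\fl$ is prime to $S$ and $\vp_0$, has exponents at most $4$, and has norm $X^{O(1)}$. Then $\Mt_3=\int\lambda_\sigma^*(\fl)\,\ud\nu(\sigma)$, where $\nu\geqslant0$ and $L(\half,\pi)^3\preccurlyeq\nu(\{\pi\})$.

\subsection{Bounding the twisted moment}
The argument of \S\ref{Deg} gives $\Dt_3=0$. By (3) and Lemma \ref{Twist}, we have $\Dt_4^\pm\preccurlyeq\delta X^{1/2}\Nr(\fl)^{-1/2}$.

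On unitary characters, the product of the dual weights is $\preccurlyeq\delta\,\Nr(\fl)^{-1/2}$. Up to a negligible error, it is supported in a box $\Cond(\chi_v)\leqslant Q_v$ with $\prod_vQ_v\preccurlyeq X^{1/2}\Nr(\fl)/\delta$. The fourth moment of $L(\half,\chi)$ over such a box is $O((\prod_vQ_v)^{1+\epsilon})$ by \cite[Theorem 1.11]{BFW}. Since $\lambda_\sigma(\vp^k)=\sum_{j\leqslant k}q^{-j/2}\lambda^*_\sigma(\vp^{k-j})$, Theorem \ref{Moto} yields
\begin{equation}\label{Tw}
\int\lambda_\sigma(\fl)\,\ud\nu(\sigma)\preccurlyeq X^{1/2}\big(\delta\,\Nr(\fl)^{-1/2}+\Nr(\fl)^{1/2}\big).
\end{equation}

\subsection{Amplification}
Now let $P=X^\epsilon\delta^{1/3}$, and let $\vp$ run over the primes outside $S\cup\{\vp_0\}$ with norm in $(P,2P]$. There are $\gg P/\log P$ of them. As in \cite{DFI}, the inequality $|\lambda_\pi(\vp)|+|\lambda_\pi(\vp^2)|\geqslant1$ provides $k\in\{1,2\}$ and signs $x_\vp$ such that $\sum_\vp x_\vp\lambda_\pi(\vp^k)\gg P/\log P$. We have
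\[
\Big(\sum_\vp x_\vp\lambda_\sigma(\vp^k)\Big)^2=\sum_{\vp\neq\vp'}x_\vp x_{\vp'}\lambda_\sigma\big((\vp\vp')^k\big)+\sum_\vp\sum_{j=0}^k\lambda_\sigma(\vp^{2j}).
\]
Integrating against $\nu$ and using \eqref{Tw}, we get $P^2L(\half,\pi)^3\preccurlyeq X^{1/2}(\delta P+P^4)$. Therefore $L(\half,\pi)\preccurlyeq X^{1/6}\delta^{2/9}$, which is Theorem \ref{Pointwise}.\qed

\end{document}
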